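\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{The Endpoint Maximal Theorem for Symmetric Diffusion Semigroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Hi}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Osc}{\mathcal{O}}
\newcommand{\real}{\operatorname{Re}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\norm}[1]{\Vert #1\Vert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}
\maketitle

\begin{abstract}
\noindent A symmetric diffusion semigroup is contractive on $L^p$ in the sector $|\arg z|\leq\arccos|1-2/p|$, and the Stein--Cowling maximal theorem is known in every smaller sector. For $1<p<2$ we prove that the maximal operator over the whole closed sector is of weak type $(p,p)$, with a constant independent of the semigroup. Consequently $T_zf\to f$ almost everywhere as $z\to0$ in that sector, boundary rays included. The angle cannot be increased, the strong type inequality is false, and the theorem fails when $p=2$. The result also holds for functions with values in a function lattice that is $r$-convex and $r'$-concave for some $r\in(p,2]$. No UMD hypothesis is needed.
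\end{abstract}

\section{Introduction}

We determine the largest sector in which the maximal theorem of E. M. Stein \cite{St} and M. Cowling \cite{Co} holds, in its weak type form, for data in $L^p$ with $1<p<2$. Throughout, $(X,\mu)$ is a $\sigma$-finite measure space and $r'$ is the exponent conjugate to $r$.

\begin{definition}
A \emph{symmetric diffusion semigroup} is a strongly continuous semigroup $T_t=e^{-tL}$ of selfadjoint operators on $L^2(X)$ such that $\norm{T_tf}_q\leq\norm{f}_q$ for all $t\geq0$, $q\in[1,\infty]$ and $f\in L^2(X)\cap L^q(X)$.
\end{definition}

Positivity is not assumed. The spectral theorem defines $T_z$ when $\real z\geq0$. We put
\[\overline{\Gamma}_\psi=\{te^{i\varphi}:t\geq0,\ |\varphi|\leq\psi\},\qquad \psi_p=\arccos|1-2/p|.\]
Stein proved that $\sup_{t>0}|T_tf|$ is in $L^p$ when $f$ is and $p>1$. Cowling extended this to sectors of angle less than $\frac\pi2(1-|1-2/p|)$. The best general result to date is the following.

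\begin{theorem}\label{th:known}
Suppose that $1<p<\infty$ and that $\{T_t\}$ is a symmetric diffusion semigroup.
\begin{enumerate}
\item[(a)] If $z\in\overline{\Gamma}_{\psi_p}$ then $T_z$ is a contraction on $L^p(X)$.
\item[(b)] If $\psi<\psi_p$ then $f\mapsto\sup\{|T_zf|:z\in\overline{\Gamma}_\psi\}$ is bounded on $L^p(X)$.
\end{enumerate}
\end{theorem}

Part (a) is due to C. Kriegler \cite{Kr}, following D. Bakry \cite{Ba} and V. Liskevich and M. Perelmuter \cite{LP}.Part (b) is obtained by inserting the optimal functional calculus of A. Carbonaro and O. Dragi\v{c}evi\'c \cite{CD} into Cowling's Mellin transform argument.

R. Taggart \cite{Ta} carried Cowling's argument over to $L^p(X,\B)$, where $\B$ is a subquotient of an interpolation space between a Hilbert space and a UMD space. Q. Xu \cite{Xu} obtained sectorial bounds for the lattice maximal function in UMD lattices. For real times, Cowling and M. Leinert \cite{CL} proved pointwise convergence with no condition on $\B$.

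None of these results reaches the rays $\arg z=\pm\psi_p$, and there are reasons to doubt that a general theorem could. Along these rays the semigroup is in general neither positive nor analytic on $L^p$. When $p=2$ they carry the Schr\"odinger group, for which pointwise convergence fails for $L^2$ data \cite{DK}. When $p=1$ they merge into the real axis, and D. Ornstein \cite{Or} (see also \cite{Tao}) showed that the powers of a selfadjoint Markov operator need not satisfy a weak type $(1,1)$ inequality. The closest positive result that we know is that of J. Garc\'ia-Cuerva, G. Mauceri, S. Meda, P. Sj\"ogren and J. L. Torrea \cite{GMMST}. They used the Mehler kernel to prove an endpoint weak type $(p,p)$ inequality, $1<p<2$, for the finite-dimensional Ornstein--Uhlenbeck semigroup.

We show that, strictly between $p=1$ and $p=2$, the endpoint inequality holds for every semigroup. For a $\B$-valued function $F$, set
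\[\M F=\sup_z|T_zF|_\B,\qquad
\Osc_\gamma F=\sup_{z\neq z',\ zz'\neq0}\frac{|T_zF-T_{z'}F|_\B}{|\log z-\log z'|^\gamma},\]
where $z$ and $z'$ range over $\overline{\Gamma}_{\psi_p}$.

\begin{theorem}\label{th:main}
Suppose that $1<p<r\leq2$ and that $\B$ is a closed subquotient of an $r$-convex and $r'$-concave complex Banach function lattice. There are positive constants $C$ and $\gamma$, depending only on $p$, $r$ and the convexity and concavity constants, such that the following hold for every symmetric diffusion semigroup and every $F$ in $L^p(X,\B)$.
\begin{enumerate}
\item[(a)] If $z\in\overline{\Gamma}_{\psi_p}$ then $T_z\otimes I_\B$ extends to an operator on $L^p(X,\B)$, again denoted by $T_z$, of norm at most $C$.
\item[(b)] The functions $T_zF$ have representatives such that, for almost every $x$, the map $z\mapsto T_zF(x)$ is continuous on $\overline{\Gamma}_{\psi_p}$. In particular, $T_zF(x)\to F(x)$ as $z\to0$ in $\overline{\Gamma}_{\psi_p}$.
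\item[(c)] For these representatives and every positive $\lambda$,
\[\mu\{\M F+\Osc_\gamma F>\lambda\}\leq C^p\lambda^{-p}\norm{F}_p^p.\]
\end{enumerate}
\end{theorem}

To our knowledge, (b) and (c) are new even when $\B=\CC$. The theorem covers Hilbert spaces, and Lebesgue and Sobolev spaces with exponent strictly between $p$ and $p'$. For $p$ near $1$ it covers any given superreflexive function lattice \cite[Section 1.f]{LT}. We do not settle the endpoint inequality for $p>2$, and our proof does not apply to the Schatten ideals.

The main idea is as follows. At angular distance $\varepsilon$ from the boundary, the orbit $z\mapsto T_zF(x)$ may oscillate on the relative scale $\varepsilon$. We gather its values over a much longer window, of relative length $\delta$, into one Hilbert-space-valued function. This function solves a system whose components diffuse at slightly different speeds. The dissipation lost in this way is only of order $\delta^2$, so the system is still dissipative on $L^p$ when $\varepsilon\ll\delta\ll\sqrt\varepsilon$. Measuring a short oscillation in $L^2$ of the window then gains the factor $(\varepsilon/\delta)^{1-p/2}$. Since $p<2$, the scales can be summed.

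Section \ref{s:graphs} reduces the problem to finite graphs. Section \ref{s:diss} contains the pointwise dissipativity inequality, from which Section \ref{s:energy} derives an energy estimate near the boundary rays. The maximal theorem for graphs is proved in Section \ref{s:max}. Section \ref{s:sharp} shows that the result is sharp, and Section \ref{s:proof} completes the proof of Theorem \ref{th:main}.

From now on $p$ and $r$ are fixed, $\psi=\psi_p$ and $k_s=|1-2/s|$, so that
\[\cos\psi=k_p>k_r=k_{r'}.\]
In Sections \ref{s:diss}--\ref{s:max} all constants, including those implied by $\lesssim$, depend only on $p$ and $r$. Every statement about the ray $\arg z=\psi$ has a counterpart for $\arg z=-\psi$ with the same proof.

\section{Reduction to finite graphs}\label{s:graphs}

\begin{definition}
(a) If $X$ is finite, we call $L$ a \emph{graph Laplacian} when
\begin{equation}\label{eq:graph}
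\ip{Lf}{g}_{L^2(\mu)}=\sum_ec_e\big(f(x_e)-\omega_ef(y_e)\big)\overline{\big(g(x_e)-\omega_eg(y_e)\big)},
\end{equation}
where the sum is finite, $c_e\geq0$, $x_e,y_e\in X$ and $|\omega_e|=1$.

(b) A lattice norm $N$ on $\R^n$ is \emph{regular} if it is smooth on $(0,\infty)^n$, the function $y\mapsto N(y^{1/r})^r$ is convex on $[0,\infty)^n$, and $y\mapsto N(y^{1/r'})^{r'}$ is concave there. Powers are taken coordinatewise.
\end{definition}

\begin{theorem}\label{th:finite}
Suppose that $L$ is a graph Laplacian and that $\B=\CC^n$ has the norm $N(|v_1|,\dots,|v_n|)$, with $N$ regular. Then (a) and (c) of Theorem \ref{th:main} hold for $T_z=e^{-zL}$, with $C$ and $\gamma$ depending only on $p$ and $r$.
\end{theorem}

This is proved in Section \ref{s:max}. The passage to graphs in the next lemma is a familiar device; see \cite{Kr,HKV}.

\begin{lemma}\label{lem:reduce}
Assume Theorem \ref{th:finite}. In the setting of Theorem \ref{th:main}, suppose that $F$ is a simple function in $L^p(X,\B)$. Then $\norm{T_zF}_p\leq C\norm F_p$ on $\overline\Gamma_\psi$, and (c) holds when the suprema are restricted to any finite subset of $\overline\Gamma_\psi$.
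\end{lemma}

\begin{proof}
Both inequalities survive convergence in measure of the finitely many functions $T_zF$ involved.

Lifting the values of $F$, we may suppose that $\B$ is the lattice itself. It has an equivalent lattice norm whose convexity and concavity constants are both $1$ \cite[Proposition 1.d.8]{LT}. Being $r'$-concave, it is order continuous. By approximation we may therefore suppose that $F$ takes its values in the span of finitely many disjoint indicators, with lattice norm $N$, say. Replace $N(x)$ by
\[\Big(\int N(y_1x_1,\dots,y_nx_n)^2b(y)\dd y\Big)^{1/2},\]
where $b$ is a smooth probability density supported in $(1,2)^n$. This changes the norm by a factor of at most $2$. The new norm is smooth on $(0,\infty)^n$. It is regular by Minkowski's inequality in $L^{2/r}$ and its reverse in $L^{2/r'}$.

By the spectral theorem, $e^{-z(I-T_h)/h}\to T_z$ strongly on $L^2$ as $h\to0$. Let $P$ be the orthogonal projection onto the span of the indicators of finitely many disjoint sets $A_j$ of finite positive measure, chosen so that $PF=F$. These projections form a net which tends strongly to $I$. So it suffices to treat $P(I-T_h)P/h$, acting on functions of $j$ with weights $\mu_j=\mu(A_j)$.

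The matrix $\tau_{jk}=\ip{T_h1_{A_k}}{1_{A_j}}$ is Hermitian, and $\sum_k|\tau_{jk}|\leq\mu_j$ by contractivity on $L^1$. Writing $\tau_{jk}=\omega_{jk}|\tau_{jk}|$, we have
\[\ip{(I-T_h)f}{g}=\sum_j\Big(\mu_j-\sum_k|\tau_{jk}|\Big)f_j\bar g_j
+\frac12\sum_{j,k}|\tau_{jk}|(f_j-\omega_{jk}f_k)\overline{(g_j-\omega_{jk}g_k)}.\]
This has the form (\ref{eq:graph}). For the first sum, take $x_e=y_e$ and $\omega_e=-1$.
\end{proof}

Graph Laplacians obey an exact chain rule. Attach a copy of $[0,1]$ to each $e$, and let $\nu$ be $c_e$ times Lebesgue measure on it. Given a vector-valued function $U$ on $X$, put
\[U(e,\theta)=\theta U(x_e)+(1-\theta)\omega_eU(y_e),\qquad U'=U(x_e)-\omega_eU(y_e).\]

\begin{lemma}\label{lem:chain}
Suppose that $U$ takes values in a Hilbert space $V$ and that $Z$ is a bounded operator on $V$. If $\Theta:V\to V$ is of class $C^1$ and $\Theta(\omega v)=\omega\Theta(v)$ whenever $|\omega|=1$, then
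\[\int_X\ip{ZLU}{\Theta(U)}\dd\mu=\int\ip{ZU'}{D\Theta(U)U'}\dd\nu.\]
\end{lemma}

\begin{proof}
Apply (\ref{eq:graph}), and note that $\Theta(U(x_e))-\omega_e\Theta(U(y_e))$ is the increment of $\Theta(U(e,\theta))$ over $0\leq\theta\leq1$.
\end{proof}

In particular, suppose that $\partial_tU=-ZLU$ and that $\Psi:V\to\R$ is of class $C^2$ with $\Psi(\omega v)=\Psi(v)$. Taking $\Theta$ to be the gradient of $\Psi$ gives
\begin{equation}\label{eq:lyap}
\frac{\mathrm d}{\mathrm dt}\int_X\Psi(U)\dd\mu=-\int D^2\Psi(U)[ZU',U']\dd\nu.
\end{equation}

\section{Dissipativity for lattice norms}\label{s:diss}

Fix a regular norm $N$. For $x$ in $(0,\infty)^n$ and $a,g$ in $\R^n$, put
\[\pi_i=\pi_i(x)=\frac{x_i\partial_iN(x)}{N(x)},\qquad
q(a,g)=\frac1{N(x)}\sum_{i,j}x_ix_j\partial_i\partial_jN(x)\,a_ig_j.\]
By homogeneity, $\pi$ is a probability vector. We write $\Cov$ for covariance with respect to it.

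\begin{lemma}\label{lem:lattice}
\begin{enumerate}
\item[(a)] If $y\in[0,\infty)^n$ then
\[\Big(\sum\pi_i(y_i/x_i)^r\Big)^{1/r}\leq\frac{N(y)}{N(x)}\leq\Big(\sum\pi_i(y_i/x_i)^{r'}\Big)^{1/r'}.\]
In particular, every $\pi_i$ is positive.
\item[(b)] $(r-1)\Cov(a,a)\leq q(a,a)\leq(r'-1)\Cov(a,a)$.
\item[(c)] The derivative of $\sum g_i\pi_i(x)$ in the direction $(a_ix_i)_i$ is $\Cov(a,g)+q(a,g)$.
\item[(d)] If $0<\eta\leq1$ and $\eta y\leq x\leq y$, then $\sum_i\min(\pi_i(x),\pi_i(y))\gtrsim\eta^{r'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
A convex function which is homogeneous of degree one lies above its differential at any point, and a concave one lies below. This gives (a).

The second derivative of $t\mapsto N(x(1+sta)^{1/s})^s$ at $0$ is
\[sN(x)^s\big(q(a,a)-(s-1)\Cov(a,a)\big).\]
Taking $s=r$ and $s=r'$ gives (b). Part (c) is a direct differentiation.

For (d), let $A=\{i:\pi_i(x)\leq\pi_i(y)\}$ and $\theta=\sum_A\pi_i(y)$. By (a),
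\[\sum_A\pi_i(x)\geq\Big(\frac{N(x1_A)}{N(x)}\Big)^{r'}\geq\Big(\frac{\eta N(y1_A)}{N(y)}\Big)^{r'}\geq\eta^{r'}\theta^{r'/r}.\]
So the sum in (d) is at least $\eta^{r'}\theta^{r'/r}+1-\theta$.
\end{proof}

Suppose that $\K$ is a Hilbert space. For $w$ in $\K^n$ put $|w|=N(|w_1|,\dots,|w_n|)$. Operators on $\K$ act on $\K^n$ coordinatewise. If every $w_i$ is nonzero, evaluate $\pi$ at $x=(|w_i|)_i$ and define
\[\ip{\xi}{\tilde\xi}_w=\sum_i\pi_i\frac{\ip{\xi_i}{\tilde\xi_i}}{|w_i|^2},\qquad\norm{\xi}_w^2=\ip\xi\xi_w.\]
Thus $\norm w_w=1$, and $\norm{Z\xi}_w\leq\norm Z\,\norm\xi_w$ for every operator $Z$ on $\K$.

The next lemma belongs to the same circle of ideas as the dissipativity criteria in \cite{Ba,LP,CM}. What matters for us is that the error is quadratic in $d$.

\begin{lemma}\label{lem:diss}
There are positive constants $c$, $C$ and $d_0$ with the following property. Let $\Psi(w)=\Phi(|w|)$, where $\Phi\in C^2(0,\infty)$ and $\Phi'>0$. At a point $w$ with nonzero coordinates, put
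\[m=|w|\Phi'(|w|),\qquad s=1+|w|\Phi''(|w|)/\Phi'(|w|),\]
and suppose that $p\leq s\leq2$. Let $Z$ be an operator on $\K$ with $\norm{Z-e^{i\psi}}\leq d\leq d_0$, and put $\zeta=\ip{Zw}w_w$. If $\xi=\alpha w+\xi^\perp$, where $\alpha\in\CC$ and $\ip{\xi^\perp}w_w=0$, then
\[D^2\Psi(w)[Z\xi,\xi]\geq m\Big\{\Big(\frac s2(\real\zeta-k_s|\zeta|)-Cd^2\Big)|\alpha|^2+c\norm{\xi^\perp}_w^2\Big\}.\]
\end{lemma}

\begin{proof}
Let $b=m^{-1}D^2\Psi(w)$. Put $a_i=\real\ip{\xi_i}{w_i}/|w_i|^2$, and define $\tilde a$ from $\tilde\xi$ in the same way. The chain rule gives
\[b(\xi,\tilde\xi)=\real\ip\xi{\tilde\xi}_w+(s-2)\Big(\sum\pi_ia_i\Big)\Big(\sum\pi_i\tilde a_i\Big)+q(a,\tilde a)-\Cov(a,\tilde a).\]
By Lemma \ref{lem:lattice}(b), there is a real orthonormal basis $e_0=1,e_1,\dots,e_{n-1}$ of $L^2(\pi)$ which diagonalises $q$. For $j\geq1$ the eigenvalues have the form $s_j-1$, with $s_j\in[r,r']$. Put $s_0=s$ and $w^j=(e_j(i)w_i)_i$. The vectors $w^j$ are orthonormal for $\ip\cdot\cdot_w$, we have $w^0=w$, and
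\[b(\xi,\tilde\xi)=\real\ip\xi{\tilde\xi}_w+\sum_j(s_j-2)\real\ip\xi{w^j}_w\,\real\ip{\tilde\xi}{w^j}_w.\]
Hence $b$ is bounded by $r'$. Moreover, $\CC w$ and its orthogonal complement are also orthogonal for $b$.

For all complex $\zeta$ and $\alpha$ and all $s>1$,
\begin{align*}
|\alpha|^2\real\zeta+(s-2)\real(\zeta\alpha)\real\alpha
&=\frac s2|\alpha|^2\real\zeta+\frac{s-2}2\real(\zeta\alpha^2)\\
&\geq\frac s2(\real\zeta-k_s|\zeta|)|\alpha|^2.
\end{align*}
This bounds $b(\alpha Zw,\alpha w)=b(\alpha\zeta w,\alpha w)$ from below. Applied with $e^{i\psi}$ and $s_j$ to the coordinates of $\xi^\perp$, it also gives
\[b(e^{i\psi}\xi^\perp,\xi^\perp)\geq\tfrac12(k_p-k_r)\norm{\xi^\perp}_w^2.\]
Put $Y=Z-e^{i\psi}$. By orthogonality, what remains of $b(Z\xi,\xi)$ is
\[b(\alpha Yw,\xi^\perp)+b(Y\xi^\perp,\alpha w)+b(Y\xi^\perp,\xi^\perp).\]
Its modulus is at most $r'd\,(2|\alpha|\,\norm{\xi^\perp}_w+\norm{\xi^\perp}_w^2)$, and Young's inequality finishes the proof.
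\end{proof}

\section{An energy estimate near the boundary}\label{s:energy}

Assume the hypotheses of Theorem \ref{th:finite} and fix a nonzero $F:X\to\CC^n$. Let $\varepsilon_0$ be a sufficiently small constant. For $0<\varepsilon\leq\varepsilon_0$, define
\begin{equation}\label{eq:parameters}
\eta=\varepsilon^{1/(r'+4)},\qquad\delta=\delta(\varepsilon)=\varepsilon/\eta^2.
\end{equation}
Thus $\delta^2=\varepsilon\eta^{r'}$. Consider the rectangles
\[D=[-2\delta,2\delta]\times[\varepsilon/2,3\varepsilon],\qquad D_0=[-\delta,\delta]\times[\varepsilon,2\varepsilon],\]
with coordinates $(\rho,\sigma)$. Let $\Hi=L^2(D)$, with normalised Lebesgue measure. We use three operators on $\Hi$:
\begin{itemize}
\item $Z$ is multiplication by $z(\rho,\sigma)=e^{\rho+i(\psi-\sigma)}$;
\item $\Pi$ is averaging in the variable $\sigma$;
\item $\Lambda=(I-\Pi)+\eta\Pi$.
\end{itemize}
The operator $Z$ differs by $O(\varepsilon)$ from multiplication by $e^{\rho+i\psi}$, which commutes with $\Pi$. Since $\varepsilon/\eta\leq\delta$, it follows that
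\begin{equation}\label{eq:comm}
\norm{[\Pi,Z]}+\norm{[\Lambda,Z]}\lesssim\varepsilon,\qquad
\norm{Z-e^{i\psi}}+\norm{\Lambda Z\Lambda^{-1}-e^{i\psi}}\lesssim\delta.
\end{equation}
Define $\Hi^n$-valued functions on $[0,\infty)\times X$ by
\[U(t,x)(\rho,\sigma)=T_{tz(\rho,\sigma)}F(x),\qquad W=\Lambda U.\]
They satisfy $\partial_tU=-ZLU$ and $\partial_tW=-\Lambda Z\Lambda^{-1}LW$. The purpose of $\Lambda$ is to damp the slowly varying part of the orbit, which would otherwise hide a short oscillation.

Choose a smooth radial probability density $\phi$ supported in the disc of radius $1/2$, and put $\phi_\varepsilon=\varepsilon^{-2}\phi(\cdot/\varepsilon)$. For $j=1,2$, define
\[A_jh=1_{D_0}\cdot\big((\varepsilon^j\partial_\sigma^j\phi_\varepsilon)*h\big).\]
Then $\norm{A_j}\lesssim1$ and $A_j\Pi=0$. Since $U$ is holomorphic in $\rho-i\sigma$, the mean value property gives
\begin{equation}\label{eq:A2}
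A_2W=A_2U=1_{D_0}\,\varepsilon^2\partial_\sigma^2U.
\end{equation}
Also $\partial_\sigma U=itZLU$, so that
\begin{equation}\label{eq:R}
A_2W=\varepsilon A_1\partial_\sigma U=\varepsilon tRLW,\qquad R=iA_1Z\Lambda^{-1}.
\end{equation}
Here $\norm R\lesssim1+\varepsilon/\eta\lesssim1$, because $A_1Z\Pi=A_1[Z,\Pi]$.

\begin{proposition}\label{prop:energy}
For every positive $\lambda$,
\[\int_0^\infty\!\!\int_{\{|W|\leq\lambda\}}|A_2W|^{r'}\dd\mu\,\frac{\mathrm dt}t\lesssim\varepsilon\lambda^{r'-p}\norm F_p^p.\]
\end{proposition}

\begin{proof}
To avoid vanishing coordinates, let $\K=\Hi\oplus\CC$ and choose $\kappa>0$. Both on $X$ and on the edges, put
\[u_i=(U_i,\kappa),\qquad w_i=(W_i,\kappa).\]
We regard $U'$ and $W'$ as elements of $\K^n$ whose added components vanish. On the added summand, $Z$ acts by $z(0,\varepsilon)$ and $\Lambda$ by $1$. Then (\ref{eq:comm}) persists, $w=\Lambda u$ and
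\[\eta|u_i|\leq|w_i|\leq|u_i|.\]
The numbers $|u_i|$ and $|w_i|$ are smooth functions of $U$ and $W$, and are unchanged when these are multiplied by a unimodular scalar. So Lemma \ref{lem:chain} and (\ref{eq:lyap}) apply. As $X$ is finite, we may take $\kappa$ so small that $|w|\leq|W|+\lambda$ and $\int|u(0)|^p\dd\mu\leq2\norm F_p^p$.

On the edges, take the orthogonal decompositions
\[U'=\alpha u+u^\perp,\qquad W'=\beta w+w^\perp\]
with respect to $\ip\cdot\cdot_u$ and $\ip\cdot\cdot_w$ respectively.

\smallskip
\noindent\emph{Step 1: the energy of $U$.}
The function $g(\zeta)=\real\zeta-k_p|\zeta|$ is concave and Lipschitz. On $D$,
\[g(z(\rho,\sigma))=e^\rho\big(\cos(\psi-\sigma)-\cos\psi\big)\gtrsim\varepsilon.\]
The number $\ip{Zu}u_u$ lies in the convex hull of $z(D)$, so $g(\ip{Zu}u_u)\gtrsim\varepsilon$. Apply Lemma \ref{lem:diss} with $\Phi(y)=y^p$. The error $C\delta^2=C\varepsilon\eta^{r'}$ is absorbed when $\varepsilon_0$ is small. Integrating (\ref{eq:lyap}) gives
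\begin{equation}\label{eq:EU}
\int_0^\infty\!\!\int\mathcal E\dd\nu\dd t\lesssim\norm F_p^p,\qquad
\mathcal E=|u|^p\big(\varepsilon|\alpha|^2+\norm{u^\perp}_u^2\big).
\end{equation}

\noindent\emph{Step 2: the energy of $W$ at low levels.}
Now take $\Phi(y)=((\lambda^2+y^2)^{p/2}-\lambda^p)/p$, so that $0\leq\Phi(y)\leq y^p$. In the notation of Lemma \ref{lem:diss},
\[m=|w|^2(\lambda^2+|w|^2)^{p/2-1}\leq|w|^p,\qquad s=2-\frac{(2-p)|w|^2}{\lambda^2+|w|^2}.\]
Thus $k_s\leq k_p$ everywhere. Where $|w|\leq3\lambda$, we have $k_p-k_s\gtrsim1$ and $m\gtrsim\lambda^{p-2}|w|^2$.

Let $\tilde Z=\Lambda Z\Lambda^{-1}$ and
\[\zeta=\ip{\tilde Zw}w_w=\ip{Zw}w_w+\ip{[\Lambda,Z]u}w_w.\]
The function $g$ is positive at the first term. By (\ref{eq:comm}) and Lemma \ref{lem:lattice}(a), the second has modulus at most
\[C\varepsilon\sum\pi_i|u_i|/|w_i|\leq C\varepsilon|u|/|w|.\]
We also have $|\zeta|\geq1/2$ and $\delta^2\leq\varepsilon|u|/|w|$. So Lemma \ref{lem:diss} yields
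\begin{equation}\label{eq:DW}
D^2\Psi(w)[\tilde ZW',W']\geq cm\big(1_{\{|w|\leq3\lambda\}}|\beta|^2+\norm{w^\perp}_w^2\big)-C\varepsilon m\frac{|u|}{|w|}|\beta|^2.
\end{equation}

To control the last term we compare $\beta$ with $\alpha$. Since $W'=\Lambda U'$, we have $(\beta-\alpha)w=\Lambda u^\perp-w^\perp$. Hence, for every $i$,
\[|\beta-\alpha|\leq\eta^{-1}\frac{|u_i^\perp|}{|u_i|}+\frac{|w_i^\perp|}{|w_i|}.\]
Square this, multiply by the smaller of the weights $\pi_i$ at $u$ and at $w$, and sum over $i$. Lemma \ref{lem:lattice}(d) gives
\[|\beta-\alpha|^2\lesssim\eta^{-r'-2}\big(\norm{u^\perp}_u^2+\norm{w^\perp}_w^2\big).\]
Now $m|u|/|w|\leq\min(|u|^p,m/\eta)$ and $\varepsilon\eta^{-r'-3}=\eta$. Therefore
\[\varepsilon m\frac{|u|}{|w|}|\beta|^2\lesssim\mathcal E+\eta m\norm{w^\perp}_w^2.\]
The second term is absorbed in (\ref{eq:DW}) when $\varepsilon_0$ is small. Integrating (\ref{eq:lyap}) and using (\ref{eq:EU}), we obtain
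\begin{equation}\label{eq:EW}
\int_0^\infty\!\!\int_{\{|w|\leq3\lambda\}}|w|^2\norm{W'}_w^2\dd\nu\dd t\lesssim\lambda^{2-p}\norm F_p^p.
\end{equation}

\noindent\emph{Step 3: from energy to oscillation.}
Choose a smooth function $\chi:[0,\infty)\to[0,1]$ which is $1$ on $[0,2]$ and $0$ on $[3,\infty)$. With $\pi$ evaluated at $w$, put
\[\Theta(W)_i=\chi(|w|/\lambda)\,|w|^2\cdot\pi_i\cdot\frac{A_2W_i}{|w_i|^2}.\]
We claim that, for $\xi$ in $\Hi^n$,
\begin{equation}\label{eq:DTheta}
|\ip{R\xi}{D\Theta(W)\xi}|\lesssim1_{\{|w|\leq3\lambda\}}|w|^2\norm\xi_w^2.
\end{equation}
Put $h_i=\ip{R\xi_i}{A_2W_i}/|w_i|^2$. Then $|h_i|\lesssim|\xi_i|/|w_i|$, so $\norm h_{L^2(\pi)}\lesssim\norm\xi_w$. We differentiate the three factors of $\Theta$ in turn. The derivative of the first is $O(|w|^2\norm\xi_w)$, and it multiplies $\sum\pi_ih_i$. The derivative of $\pi$, paired with $h$, is $O(\norm\xi_w^2)$ by parts (b) and (c) of Lemma \ref{lem:lattice}. The derivative of the third is $O(|\xi_i|/|w_i|^2)$. This proves (\ref{eq:DTheta}).

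By (\ref{eq:R}), Lemma \ref{lem:chain} and (\ref{eq:DTheta}),
\begin{align*}
\int_X\chi(|w|/\lambda)|w|^2\norm{A_2W}_w^2\dd\mu
&=\varepsilon t\int_X\ip{RLW}{\Theta(W)}\dd\mu\\
&\lesssim\varepsilon t\int_{\{|w|\leq3\lambda\}}|w|^2\norm{W'}_w^2\dd\nu.
\end{align*}
Finally, $|A_2W_i|\lesssim|w_i|$ and $r'\geq2$, so Lemma \ref{lem:lattice}(a) gives
\[|A_2W|^{r'}\lesssim|w|^{r'}\norm{A_2W}_w^2.\]
Where $|W|\leq\lambda$ we have $|w|\leq2\lambda$. The proposition now follows from (\ref{eq:EW}).
\end{proof}

\section{The maximal theorem on a finite graph}\label{s:max}

We now prove Theorem \ref{th:finite}. For part (a), apply (\ref{eq:lyap}) and Lemma \ref{lem:diss} with $Z=e^{\pm i\psi}$, $d=0$ and $\Phi(y)=y^p$. As before, we append $\kappa$ to each coordinate, and then let $\kappa\to0$. This shows that $T_z$ is a contraction on $L^p(X,\B)$ when $z$ lies on a boundary ray. Every point of $\overline\Gamma_\psi$ is a sum of two such points.

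For part (c), fix $x$ and write $G(\rho,\sigma)=T_{z(\rho,\sigma)}F(x)$, where $\rho\in\R$ and $0\leq\sigma\leq2\psi$. This is a finite combination of functions $e^{-\tau z}$ with $\tau\geq0$. So $G$ and its derivatives are bounded, and all suprema below are finite. Integrals of $|G|^2$ and similar expressions are taken coordinatewise.

Let $\varepsilon$ run through the numbers $2^{-j}\varepsilon_0$, $j\geq0$, and put $Q_\varepsilon(\rho)=(\rho,0)+D_0$. Define
\[\gamma=\frac{2-p}{2r'(r'+4)},\qquad
H_+(x)=\sup_{\varepsilon,\rho}\ \varepsilon^{1-\gamma}N\Big(\Big(\iint_{Q_\varepsilon(\rho)}|\partial_\sigma^2G|^2\Big)^{1/2}\Big).\]
Define $H_-$ in the same way from the lower ray, and put
\[H=\max(H_+,H_-),\qquad M=\sup_{t>0}|T_tF|_\B.\]

\begin{lemma}\label{lem:pointwise}
At every point of $X$,
\[\M F+\Osc_\gamma F\lesssim H+M,\qquad\sup_{t>0}|W(t)|\lesssim\eta\,(H+M),\]
the second inequality holding for each $\varepsilon$.
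\end{lemma}

\begin{proof}
Let $M_0$ be the supremum of $|T_zF(x)|_\B$ over $\overline\Gamma_{\psi-\varepsilon_0/2}$, and let $K=H+M_0$. We first prove both inequalities with $K$ in place of $H+M$. For an interval $I$ of length $\ell$, write
\[[h]_{I,\sigma}=N\Big(\Big(\frac1\ell\int_I|h(\rho,\sigma)|^2\dd\rho\Big)^{1/2}\Big).\]
Suppose that $0<\sigma\leq3\varepsilon_0$ and $\ell\leq8\delta(\sigma)$, where $\delta(\cdot)$ is the increasing function in (\ref{eq:parameters}). We claim that
\begin{equation}\label{eq:window}
[\partial_\sigma^2G]_{I,\sigma}\lesssim\sigma^{\gamma-2}\min(1,\sigma/\ell)^{1/2}K.
\end{equation}
If $\sigma\leq\varepsilon_0$, the mean value inequality on discs of radius $\sigma/2$ gives
\[\frac1\ell\int_I|\partial_\sigma^2G|^2\dd\rho\lesssim\sigma^{-2}\min(1,\sigma/\ell)\iint_Q|\partial_\sigma^2G|^2,\]
where $Q$ is the $\sigma/2$-neighbourhood of $I\times\{\sigma\}$. This set is covered by boundedly many rectangles $Q_\varepsilon(\rho)$ with $\varepsilon$ comparable to $\sigma$, and (\ref{eq:window}) follows. If $\sigma\geq\varepsilon_0$, then $G$ and its first two derivatives on $I\times\{\sigma\}$ are bounded coordinatewise by a constant times the integral of $|G|$ over the $\varepsilon_0/2$-neighbourhood. Their seminorms are therefore $O(M_0)$, which proves (\ref{eq:window}) in this case too.

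Integrating (\ref{eq:window}) twice, downwards from $3\varepsilon_0$, gives
\begin{equation}\label{eq:window2}
[\partial_\sigma G]_{I,\sigma}\lesssim\min\big(\sigma^{\gamma-1},(\sigma\ell)^{-1/2}\big)K,\qquad[G]_{I,\sigma}\lesssim K.
\end{equation}
Take $I=\log t+[-2\delta,2\delta]$, which is admissible for all $\sigma\geq\varepsilon/2$. By Minkowski's inequality,
\[|(I-\Pi)U(t)|\leq\int_{\varepsilon/2}^{3\varepsilon}[\partial_\sigma G]_{I,\sigma}\dd\sigma\lesssim(\varepsilon/\delta)^{1/2}K=\eta K,\]
and similarly $|\Pi U(t)|\lesssim K$. Hence $|W(t)|\lesssim\eta K$.

Next, shrink $I$ to a point in (\ref{eq:window2}). This gives $|G|_\B\lesssim K$ and $|\partial_\sigma G|_\B\lesssim\sigma^{\gamma-1}K$, and the same holds near the lower ray. Thus $\M F\lesssim K$. In the rest of the strip, the derivative of $G$ is $O(K)$ by Cauchy's estimate. Two points at a small distance $h$ may be joined by moving a distance $h$ into the strip, across, and back. Integration along this path shows that $\Osc_\gamma F\lesssim K$.

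It remains to remove $M_0$. Put $\theta=\varepsilon_0/(2\psi)$. The three lines theorem, applied between the real axis and each boundary ray, gives
\[M_0\leq M^\theta(\M F)^{1-\theta}\lesssim M^\theta K^{1-\theta}.\]
As $K$ is finite, Young's inequality yields $K\lesssim H+M$.
\end{proof}

Let $L_0$ be the graph Laplacian obtained by replacing every $\omega_e$ with $1$. Entrywise, $|I-tL/j|\leq I-tL_0/j$ for large $j$, and so $|T_tF|_\B\leq e^{-tL_0}|F|_\B$. The semigroup $e^{-tL_0}$ is symmetric and Markovian. Stein's maximal theorem \cite[p.~73]{St} bounds its maximal operator over real times on $L^p$ by a constant depending only on $p$. Hence
\begin{equation}\label{eq:stein}
\norm M_p\lesssim\norm F_p.
\end{equation}

It remains to estimate $H$. Given $\tau>0$, let
\[E(\tau)=\{\tau<H\leq2\tau,\ M\leq\tau\}.\]
Let $E_\varepsilon$ be the set of points of $E(\tau)$ at which, for some $\rho$, the expression defining $H_+$ exceeds $\tau$ at the scale $\varepsilon$. These sets and their counterparts for $H_-$ cover $E(\tau)$.

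Suppose that $x\in E_\varepsilon$. By the triangle inequality, that expression exceeds $\tau/2$ when $Q_\varepsilon(\rho)$ is replaced by either its left half or its right half, whichever gives more. This half lies in $Q_\varepsilon(\log t)$ for all $\log t$ in an interval of length $\delta$. The area of $D$ is $10\varepsilon^2/\eta^2$, so (\ref{eq:A2}) shows that, for these $t$,
\[|A_2W(t,x)|\gtrsim\varepsilon^\gamma\eta\tau.\]
By Lemma \ref{lem:pointwise}, we also have $|W(t,x)|\leq C\eta\tau$ for all $t$. Proposition \ref{prop:energy}, with $\lambda=C\eta\tau$, now gives
\[\mu(E_\varepsilon)\,\delta\,(\varepsilon^\gamma\eta\tau)^{r'}\lesssim\varepsilon\,(\eta\tau)^{r'-p}\norm F_p^p.\]
Since $\varepsilon/\delta=\eta^2$ and $\varepsilon^{\gamma r'}=\eta^{1-p/2}$, this reads
\[\mu(E_\varepsilon)\lesssim\eta^{1-p/2}\,\tau^{-p}\norm F_p^p.\]
As $p<2$, we may sum over $\varepsilon$ to obtain $\mu(E(\tau))\lesssim\tau^{-p}\norm F_p^p$. Finally,
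\[\{H>\tau\}\subseteq\{M>\tau\}\cup\bigcup_{j\geq0}E(2^j\tau).\]
Together with (\ref{eq:stein}), this shows that $\mu\{H+M>2\tau\}\lesssim\tau^{-p}\norm F_p^p$. Lemma \ref{lem:pointwise} completes the proof of Theorem \ref{th:finite}.

\section{Sharpness}\label{s:sharp}

One standard example, the Laplacian with drift on the line, shows that neither the angle nor the type of the inequality can be improved.

\begin{proposition}
Let $X=\R$, $\mathrm d\mu=e^x\dd x$ and $Lf=-f''-f'$, and suppose that $1<p<2$.
\begin{enumerate}
\item[(a)] There is $f$ in $L^p(X)\cap L^2(X)$ such that $\M f\notin L^p(X)$.
\item[(b)] If $\psi_p<\varphi<\pi/2$, there is $f$ in $L^p(X)\cap L^2(X)$ whose maximal function over $\overline\Gamma_\varphi$ is not in weak $L^p(X)$.
\end{enumerate}
\end{proposition}

\begin{proof}
The operator $L$ comes from the Dirichlet form $\int|f'|^2\dd\mu$, so $e^{-tL}$ is a symmetric diffusion semigroup. Take $\varphi$ in $(0,\pi/2)$, and put $\beta=(1+e^{-i\varphi})/2$ and $f(x)=e^{-\beta x-x^2/4}$. A Gaussian integral and analytic continuation give
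\[T_zf(x)=(1+z)^{-1/2}\exp\Big(z(\beta^2-\beta)-\beta x-\frac{(x+(1-2\beta)z)^2}{4(1+z)}\Big).\]
For $x>0$, choose $z=xe^{i\varphi}$. The last term in the exponent vanishes, and the first equals $-\frac i2x\sin\varphi$. Hence
\[|T_zf(x)|\geq(1+x)^{-1/2}e^{-x(1+\cos\varphi)/2}.\]
If $\varphi=\psi_p$ then $(1+\cos\varphi)/2=1/p$, so that
\[\norm{\M f}_p^p\geq\int_0^\infty(1+x)^{-p/2}\dd x=\infty.\]
If $\varphi>\psi_p$ then $(1+\cos\varphi)/2<1/p$. The lower bound is decreasing in $x$, and its $p$th power multiplied by $\mu([0,x])$ is unbounded.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{s:proof}

Simple functions are dense in $L^p(X,\B)$, so Lemma \ref{lem:reduce} gives (a). By continuity, the inequality in (c) holds for every $F$ when $z$ and $z'$ are confined to a finite set. By monotone convergence, it also holds when they are confined to a countable set.

Let $\mathcal D$ be the span of the functions $v\,T_s1_A$, where $v\in\B$, $s>0$ and $\mu(A)<\infty$. Interpolation between $L^1$ and $L^2$ shows that $T_s1_A\to1_A$ in $L^p$ as $s\to0$. Thus $\mathcal D$ is dense in $L^p(X,\B)$. The $L^2$-valued function $z\mapsto T_z1_A$ is holomorphic in the open right half-plane. Its power series provide representatives which are holomorphic there for almost every $x$. That half-plane contains $s+\overline\Gamma_\psi$, so (b) holds for $F$ in $\mathcal D$. For such $F$ the suprema may be taken over a countable dense set, and (c) holds too.

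Given any $F$, write $F=\sum_{j\geq0}F_j$, where $F_j\in\mathcal D$ and $\norm{F_j}_p\leq4^{-j}$ for $j\geq1$. Then
\[\mu\{\M F_j>2^{-j}\}\leq C^p2^{-jp}\qquad(j\geq1).\]
By the Borel--Cantelli lemma, for almost every $x$ the series $\sum_jT_zF_j(x)$ converges uniformly on $\overline\Gamma_\psi$. Its sum is continuous in $z$, and by (a) it represents $T_zF$ for each $z$. This proves (b). Part (c) follows because the suprema may again be taken over a countable dense set. \qed

\end{document}
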